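\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[noend]{algorithmic}
\usepackage{algorithm}

\newcommand{\LT}{\textsc{lt}}
\newcommand{\DI}{\texttt{DI}}
\newcommand{\Tho}{\texttt{Thorup}}
\newcommand{\PR}{\texttt{PR}}
\newcommand{\lev}{\mathit{level}}
\newcommand{\born}{\mathit{born}}
\newcommand{\start}{\mathit{start}}
\newcommand{\key}{\mathit{key}}
\newcommand{\tp}{\mathit{top}}
\newcommand{\best}{\mathit{best}}
\newcommand{\out}{\mathit{out}}
\begin{document}
\title{A Faster Algorithm and a Matching Lower Bound for Fully Dynamic All-Pairs Shortest Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We give a deterministic algorithm that maintains all distances in a directed $n$-vertex graph with real edge weights in $O(n^2\log n)$ amortized time per vertex insertion or deletion. The best previous bound, due to Thorup (2004), is $O(n^2\log^2 n)$ on dense graphs. We also prove that every path-comparison-based algorithm needs $\Omega(n^2\log n)$ amortized time, even if it is randomized and knows the updates in advance. This settles the amortized complexity of the problem in that model, which contains the earlier algorithms and ours for non-negative weights. The algorithm uses the level system of Thorup and of Pontecorvi and Ramachandran. It replaces the priority queue of each vertex pair by a tournament with one round per level, in which a path may compete only after it is known to be locally shortest at that level.
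\end{abstract}

\section{Introduction}

Fully dynamic all-pairs shortest paths (APSP) is one of the basic problems of dynamic graph algorithms. A directed graph $G=(V,E)$ with real edge weights $w$ undergoes \emph{vertex updates}, each of which inserts or deletes one vertex with its incident edges. The distance matrix must be correct after every update. Any change to the edges at one vertex can be made with two updates. Throughout, $n$ and $m$ are given upper bounds on the numbers of vertices and edges, with $n\le m\le n^2$. One update can change every distance, so $\Omega(n^2)$ time per update is unavoidable.

King~\cite{King99} gave the first subcubic algorithm, for small integer weights. Demetrescu and Italiano~\cite{DI04} (the \DI{} method) introduced locally shortest paths and reached $O(n^2\log^3 n)$ amortized time for non-negative real weights. In 2004 Thorup~\cite{Thorup04} (the \Tho{} method) lowered this to $O(n^2(\log n+\log^2(m/n)))$ with a system of decremental level graphs. Pontecorvi and Ramachandran~\cite{PR15} (the \PR{} method) extended the level system to graphs with multiple shortest paths in order to maintain betweenness centrality; their time bound also carries a factor $\log^2 n$. Later work has improved the worst-case update time~\cite{CZ23,Mao24}, and has given subquadratic algorithms for unweighted graphs that answer queries without storing the matrix (see~\cite{BKP26}). To our knowledge Thorup's amortized bound has not been improved, and no lower bound above $n^2$ was known. For the related problem of transitive closure, $O(n^2)$ amortized time is achievable~\cite{DI00,Roditty08}. Table~\ref{tab:results} lists the bounds for APSP.

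In this paper we show that one of the two logarithmic factors in Thorup's bound can be removed, and that the other cannot be removed by any algorithm of the same kind. Following Karger, Koller and Phillips~\cite{KKP93}, an algorithm is \emph{path-comparison-based} if its behavior depends on the weights only through comparisons between the weights of two paths. Its output identifies a shortest path for every pair, and the distances are the weights of these paths. The algorithms of Dijkstra and Floyd--Warshall are of this kind, and so are \DI{} and \Tho{} on non-negative weights.

\medskip\noindent{\bf Our Results.}

\begin{theorem}\label{th:upper}
Let $\Sigma$ be a sequence of $N\ge1$ vertex updates on a directed graph with non-negative real edge weights. Algorithm \LT{} maintains the distance matrix during $\Sigma$ in $O(mn+N\cdot n^2\log n)$ total time, including initialization, and in $O(mn)$ space. Thus the amortized update time is $O(n^2\log n)$ once $N\ge m/n$. The algorithm is deterministic and path-comparison-based, and it reports a shortest path in time linear in its number of vertices.
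\end{theorem}

The same amortized bound holds with negative weights and negative cycles (Corollary~\ref{cor:neg}).

\begin{theorem}\label{th:lower}
Let $160n\le m\le n^2$ and $N\ge2n$. There is a sequence of at most $N$ vertex updates, starting from the empty graph and using positive integer weights, on which every path-comparison-based algorithm makes $\Omega(N\cdot n^2\log(m/n))$ comparisons. This holds in expectation for randomized algorithms that are correct with probability at least $2/3$, even if they know the whole sequence, except for the weights, in advance.
\end{theorem}

\begin{corollary}
For every fixed $\epsilon>0$ and $m\ge n^{1+\epsilon}$, the amortized complexity of fully dynamic APSP in the path-comparison model is $\Theta(n^2\log n)$.
\end{corollary}

Our starting point is the principle behind \Tho{} and \PR{}: store a path only if it is locally shortest in one of $O(\log n)$ decremental level graphs. This limits the number of stored paths to $O(n^2\log n)$ per update, but each of them still costs $O(\log n)$ time in a priority queue. We apply the same principle to the \emph{comparisons}. The candidate paths of a vertex pair play a tournament that runs from the oldest level to the newest, and a path enters the round of a level only when it is locally shortest there. The paths in one round are then internally disjoint, so a deletion spoils at most one match per round. The cost per stored path drops to a constant.

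\begin{table}[t]
\centering\small
\begin{tabular}{l|c|c|c|c}
\hline
\textbf{Paper} & \textbf{Year} & \textbf{Time per update} & \textbf{Bound} & \textbf{Algorithm}\\
\hline\hline
Chechik, Zhang~\cite{CZ23} & 2023 & $\tilde O(n^{2+41/61})$ & worst case & deterministic\\
Mao~\cite{Mao24} & 2024 & $\tilde O(n^{2.5})$ & worst case & randomized\\
\hline
Demetrescu, Italiano~\cite{DI04} & 2004 & $O(n^2\log^3 n)$ & amortized & deterministic\\
Thorup~\cite{Thorup04} & 2004 & $O(n^2(\log n+\log^2(m/n)))$ & amortized & deterministic\\
\textbf{This paper (\LT)} & 2026 & $O(n^2\log n)$ & amortized & deterministic\\
\hline
Size of the output & & $\Omega(n^2)$ & amortized & any\\
\textbf{This paper} & 2026 & $\Omega(n^2\log(m/n))$ & amortized & path-comparison\\
\hline
\end{tabular}
\medskip
\caption{Fully dynamic exact APSP with real weights and vertex updates}
\label{tab:results}
\end{table}

\noindent{\bf Discussion of the density and the model.}

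\noindent-- \underline{Density}: Theorem~\ref{th:upper} improves on \Tho{} when $m/n=2^{\omega(\sqrt{\log n})}$, and matches it otherwise. Apart from at most $n^2$ heap extractions per update, \LT{} takes $O(n^2\log(2m/n))$ amortized time. So the gap that remains for $m=n^{1+o(1)}$ comes only from the sorting in one Dijkstra-like pass.

\noindent-- \underline{Model}: Our algorithm runs on a RAM that adds and compares weights; \Tho{} needs only a pointer machine. Theorem~\ref{th:lower} does not cover methods that leave the path-comparison model, such as Fredman's trick~\cite{Fredman76} or the recent truly subcubic static algorithm of Alman and Vassilevska Williams~\cite{AV26}. We leave open whether such methods can reach $O(n^2)$ amortized time.

\medskip\noindent{\bf Overview of the Paper.}
Section~\ref{sec:neg} deals with negative weights, and all later sections assume non-negative weights. Section~\ref{sec:bkg} recalls what we use from earlier methods. Section~\ref{sec:ds} defines the level system and the tournaments, and Section~\ref{sec:algo} presents algorithm \LT. Section~\ref{sec:features} explains the two design choices that save the logarithmic factor. Section~\ref{sec:proof} proves Theorem~\ref{th:upper}, and Section~\ref{sec:lower} proves Theorem~\ref{th:lower}.

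\section{Negative Weights and Negative Cycles}\label{sec:neg}

The tools in this section are standard (see~\cite{Johnson77,Thorup04}). We include them to show that they cost nothing extra here.

\begin{corollary}\label{cor:neg}
On a sequence of $\Omega(n)$ vertex updates with arbitrary real weights, one can after each update either report that there is a negative cycle or produce the distance matrix, in $O(n^2\log n)$ amortized time.
\end{corollary}

\begin{proof}
We load the initial graph by at most $n$ insertions. Suppose first that no negative cycle ever occurs. Then the proof of Theorem~\ref{th:upper} needs non-negativity in just one place: in the heap $H$ of Section~\ref{sec:algo}, a path must come after its proper subpaths. We maintain a potential $p$ with $p(y)\le p(x)+w(x,y)$ for every edge. In $H$ we replace the weight of a path $P$ from $x$ to $y$ by $w(P)+p(x)-p(y)$. This restores the property and does not change the order of paths with the same endpoints.

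A deletion leaves $p$ valid. Before inserting $v$, we use the current distance matrix $D$ to compute $\out(y)=\min_u (w(v,u)+D(u,y))$ for all $y$, in $O(n^2)$ time. The insertion creates a negative cycle exactly when $\out(x)+w(x,v)<0$ for some edge $(x,v)$. If it does not, we set
\[
p'(v)=\min\{0,\ \min_x (p(x)+w(x,v))\},\qquad p'(y)=\min\{p(y),\ p'(v)+\out(y)\}\quad(y\ne v).
\]
The inequality holds for an old edge because it holds for both $p$ and $\out$. It holds for $(v,y)$ because $\out(y)\le w(v,y)$. It holds for $(x,v)$ by the choice of $p'(v)$ and because $\out(x)+w(x,v)\ge0$.

In general, we run the algorithm on an induced subgraph without negative cycles and keep the other vertices in a queue. A new vertex joins the queue, and a deleted vertex leaves the queue or the subgraph. After each update we move vertices from the queue to the subgraph until the queue is empty or the test above finds a negative cycle. Each vertex enters and leaves the subgraph at most once, and each update causes at most one failed test. \qed
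\end{proof}

\section{Background}\label{sec:bkg}

\subsection{The \DI{} Method \cite{DI04}}

Graphs have no loops or parallel edges. Paths are simple, and a single vertex is a path. We write $|P|$ for the number of edges of $P$, and $P[u,v]$ for its subpath from $u$ to $v$. The \emph{interior} of $P$ consists of its vertices other than the endpoints. The \emph{prefix} of $P$ omits the last edge, and the \emph{suffix} omits the first edge.

A path is \emph{locally shortest} if its prefix and suffix are shortest paths. \DI{} finds shortest paths in order of weight, and forms new candidates by joining two shortest paths that overlap in all but their outer edges. It also observes that, when shortest paths are unique, the locally shortest paths between two given vertices are internally disjoint. Lemma~\ref{lem:disjoint} below is a version of this observation.

We make shortest paths unique as follows. Vertices are positive integers. For a walk $P$, let $\mathit{code}(P)$ be the sum of $2^v$ over its interior positions $v$. From now on, \emph{the shortest path} from $x$ to $y$ is the walk that minimizes $(w(P),|P|,\mathit{code}(P))$ lexicographically.

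\begin{lemma}\label{lem:unique}
If $y$ is reachable from $x$, the shortest path from $x$ to $y$ exists, is unique and is simple. Each of its subpaths is the shortest path between its endpoints.
\end{lemma}

\begin{proof}
Removing a cycle from a walk does not increase its weight and reduces its number of edges. So minimizers exist and are simple. Replacing a subwalk by a better one improves the whole walk, so subpaths of minimizers are minimizers. Two minimizers from $x$ to $y$ have the same code, hence the same vertices. Both reach each of these vertices by a minimizer, hence after the same number of edges. So they are equal. \qed
\end{proof}

The algorithm never computes codes. Much as in \DI, it breaks ties by a largest index. Let $\tp(P)$ be the largest interior vertex of $P$, or $0$ if there is none, and let
\[
\key(P)=(w(P),\,|P|,\,\tp(P)).
\]
Keys are compared lexicographically. Lemma~\ref{lem:ties} will show that they suffice.

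\subsection{The Level Systems of \Tho{} \cite{Thorup04} and \PR{} \cite{PR15}}

Both methods group the vertices by age with a binary counter, in the style of Bentley and Saxe~\cite{BS80}. Level $i$ is rebuilt every $2^i$ updates and only loses vertices in between. It has $O(2^i)$ \emph{centers}, and it stores the locally shortest paths through them. The analysis in \PR{} rests on the invariant that every generated object is locally shortest in the one level graph where it is centered. We take from these methods the levels, the centers, the extension lists, and the use of a single Dijkstra-like pass for all levels. We also keep the division of an update into a cleanup and a fixup, and the notation $(xa,by)$ of~\cite{NPR14,PR15} for a path with first edge $(x,a)$ and last edge $(b,y)$.

\section{Data Structures for Algorithm \LT}\label{sec:ds}

Table~\ref{tab:ds} summarizes the structures defined in this section. A path $(xa,by)$ is always stored in constant space, as the vertices $x,a,b,y$ and its key.

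\begin{table}[t]
\centering\small
\begin{tabular}{|c|l|c|}
\hline
\textbf{Notation} & \textbf{Contents} & \textbf{Origin}\\
\hline\hline
\multicolumn{3}{|c|}{\textbf{Part A: Global structures}}\\
\hline
$\best(x,y)$ & best path from $x$ to $y$ offered in the current step & standard\\
$H$ & Fibonacci heap~\cite{FT87} of the paths $\best(x,y)$ not yet selected & standard\\
\hline\hline
\multicolumn{3}{|c|}{\textbf{Part B: Structures of level $i$}}\\
\hline
$S_i(x,y)$ & the confirmed path from $x$ to $y$, if any & adapted from \cite{Thorup04,PR15}\\
$L_i(M),R_i(M)$ & confirmed extensions of a core $M$ & adapted from \cite{Thorup04,PR15}\\
$U_i(Q)$ & entries whose prefix or suffix is $Q$ & adapted from \cite{DI04}\\
$T_i(x,y)$ & entries from $x$ to $y$, in groups of four & new\\
$W_i(x,y)$ & nominees waiting for their subpath from $x$ to $y$ & new\\
\hline
\end{tabular}
\medskip
\caption{Data structures}
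\label{tab:ds}
\end{table}

\subsection{A Level System for Centered Paths}

\paragraph{\bf Phases and steps.}
Let $r=\lfloor\log_2(m/n)\rfloor$, so that $2^r\le n$ and $2^rn\le m<2^{r+1}n$. The algorithm works in \emph{phases} with steps $t=0,\dots,2^r-1$. Step $0$ builds everything from scratch, and each later step handles one update. The update after step $2^r-1$ is handled by step $0$ of the next phase. From here on we consider one phase.

Let $G_t$ be the graph of step $t$, and let $\pi_t(x,y)$ be its shortest path from $x$ to $y$. Let $\born(v)$ be the step at which $v$ appears; it is $0$ for the vertices of $G_0$. A reinserted vertex counts as new. We number the vertices $1,2,\dots$ in order of appearance, so all numbers are less than $2n$. A vertex or path is \emph{alive} if it is in the current graph, and \emph{dead} after it has left. A path dies only when one of its vertices is deleted.

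\begin{lemma}\label{lem:same}
Suppose that $\pi_s(x,y)$ and $\pi_{s'}(x,y)$ are both alive, where $s,s'$ are past or current steps, and that all their interior vertices were born by step $\min(s,s')$. Then the two paths are equal.
\end{lemma}

\begin{proof}
The endpoints and all the interior vertices are present at both steps. So both paths lie in $G_s$ and in $G_{s'}$, and neither is better than the other. \qed
\end{proof}

\paragraph{\bf Levels.}
The levels are $0,\dots,r$. At step $t$ let $\start_i=2^i\lfloor t/2^i\rfloor$. An \emph{epoch} of level $i$ is a maximal run of steps with the same $\start_i$. It has at most $2^i$ steps and, for $i<r$, lies within one epoch of level $i+1$. Let $V_i$ be the set of alive vertices born by step $\start_i$, and let $V_{r+1}=\emptyset$. Then $V_0\supseteq V_1\supseteq\dots\supseteq V_r$, and $V_0$ contains all alive vertices. The vertices $v\in V_i\setminus V_{i+1}$ are the \emph{centers} of level $i$, and we write $\lev(v)=i$. For $i<r$ there are at most $2^i$ of them. During an epoch of level $i$, the sets $V_i$ and $V_{i+1}$ change only by losing deleted vertices.

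For an alive path $P$, let $\lev(P)$ be the largest $i\le r$ such that $V_i$ contains the interior of $P$. We say that $P$ is \emph{centered} in this level. It equals $\lev(\tp(P))$, or $r$ if the interior is empty. Note that the endpoints of a path play no role in its level.

\paragraph{\bf Confirmed and ready paths.}
In each step the algorithm \emph{selects} one path for every reachable pair, one after another. It will have the following property.
\begin{quote}
$(\ast)$\quad A path from $x$ to $y$ selected in step $t$ is $\pi_t(x,y)$, and all its proper subpaths were selected earlier in step $t$.
\end{quote}
Lemma~\ref{lem:correct} proves $(\ast)$ by induction on the selections. The lemmas before it use $(\ast)$ only for selections already made.

\begin{definition}
An alive path $P$ with $\lev(P)\ge i$ is \emph{confirmed} at level $i$ if it has been selected during the current epoch of level $i$. It is \emph{ready} at level $i$ if $|P|\ge2$ and its prefix and suffix are both confirmed at level $i$.
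\end{definition}

A confirmed or ready path keeps this status until it dies or the epoch ends.

\begin{lemma}\label{lem:disjoint}
At any time, the following hold for each level $i$.
\begin{enumerate}
\item[(a)] Every subpath of a confirmed path is confirmed.
\item[(b)] There is at most one confirmed path from $x$ to $y$.
\item[(c)] Two distinct ready paths from $x$ to $y$ have no common interior vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $(\ast)$. Confirmed paths were shortest at steps $\ge\start_i$, and their interior vertices were born by $\start_i$. So (b) follows from Lemma~\ref{lem:same}. For (c), let $v$ be interior to ready paths $P$ and $Q$ from $x$ to $y$. By (a), $P[x,v]$ and $Q[x,v]$ are confirmed, so they are equal by (b). Likewise $P[v,y]=Q[v,y]$. \qed
\end{proof}

The table entry $S_i(x,y)$ holds the path from $x$ to $y$ that is confirmed at level $i$, if there is one. By (a), if this path is $(xa,by)$, then its prefix is $S_i(x,b)$ and its suffix is $S_i(a,y)$.

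\paragraph{\bf Extension lists.}
A path $M\in S_i$ from $a$ to $b$ is a \emph{core} of level $i$ if $\min\{\lev(a),\lev(M),\lev(b)\}=i$. For each core we keep the lists
\[
L_i(M)=\{x: xM\in S_i\},\qquad R_i(M)=\{y: My\in S_i\},
\]
where $xM$ and $My$ denote $M$ extended by one edge. The paths that are both centered in level $i$ and ready at level $i$ are exactly the paths $xMy$ such that $M$ is a core, $x\in L_i(M)$, $y\in R_i(M)$ and $x\ne y$. The lists of one level have total length $O(n^2)$, because each path of $S_i$ accounts for at most two list elements.

\subsection{New Structures}

\paragraph{\bf Tournaments.}
For $x\ne y$, the list $T_i(x,y)$ holds the paths from $x$ to $y$ that have been \emph{admitted} to level $i$ in its current epoch. We call them \emph{entries}. An entry that dies is marked and stays in place. To find such entries, each entry is recorded in the lists $U_i(Q)$ of its prefix and of its suffix $Q$.

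The list $T_i(x,y)$ is cut into consecutive \emph{groups} of four entries, in order of admission. A group with four entries is \emph{closed}. The last group may have fewer, and is then \emph{open}. The \emph{winner} of a closed group is its alive entry of smallest key, with ties broken by position. A group whose entries are all dead has no winner. The winners of level $i+1$ are the \emph{nominees} for level $i$. The algorithm follows one rule.
\begin{quote}
{\bf Admission rule.} A path is admitted to level $i$ as soon as it is ready at level $i$ and is either centered in level $i$ or a nominee for level $i$.
\end{quote}
The two cases are exclusive, since a nominee $P$ has $\lev(P)>i$.

\paragraph{\bf Waiting lists.}
A nominee $P=(xa,by)$ for level $i$ that is not ready there waits in $W_i(x,b)$ for its prefix, or in $W_i(a,y)$ for its suffix. Readiness can be tested in constant time:
\begin{equation}\label{eq:test}
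\text{the prefix of $P$ is in $S_i$}\iff S_i(x,b)\text{ exists and }\lev(S_i(x,b))>i,
\end{equation}
and likewise for the suffix. The forward direction holds because $\lev(P)>i$. Conversely, a path of $S_i$ whose level exceeds $i$ is also in $S_{i+1}$, and $S_{i+1}(x,b)$ is the prefix of $P$.

\section{The \LT{} Algorithm}\label{sec:algo}

Algorithm~\ref{alg:step} performs one step. The levels that begin a new epoch are $0,\dots,k$, and they are emptied. The higher levels are purged of the deleted vertex, if there is one. The set $Z$ collects the nominations that these two events make necessary. The fixup then selects the shortest paths of the new graph and refills all levels.

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\STATE apply the update to the graph, and compute $\lev(u)$ for every vertex $u$
\STATE $k\leftarrow r$ if $t=0$; otherwise $k\leftarrow$ the position of the lowest $1$-bit of $t$
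\STATE empty all structures of levels $0,\dots,k$; $Z\leftarrow\emptyset$
\STATE {\bf if} $t>0$ and the update deletes $v$ {\bf then} \textsc{lt-cleanup}$(v,k)$
\STATE {\bf if} $k<r$ {\bf then} add $(P,k)$ to $Z$ for every winner $P$ of level $k+1$ \label{ln:renom}
\STATE \textsc{lt-fixup}$(Z,k)$
\end{algorithmic}
\caption{\textsc{lt-step}$(t)$}
\label{alg:step}
\end{algorithm}

\subsection{Description of \textsc{lt-cleanup}}

A path $(xa,by)$ of $S_i$ contains $v$ exactly when $x=v$ or $S_i(a,y)$ contains $v$. So a memoized recursion finds all such paths of one level in $O(n^2)$ time. An entry contains $v$ exactly when its prefix or its suffix does, so the lists $U_i$ lead to all entries that die. Each entry points to its group. New winners of level $k+1$ are left to Step~\ref{ln:renom} of Algorithm~\ref{alg:step}.

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\FOR{$i=k+1,\dots,r$}
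\FOR{each $Q\in S_i$ that contains $v$}
\STATE mark the entries in $U_i(Q)$ dead; remove $Q$ from $S_i$, along with $L_i(Q)$, $R_i(Q)$, $U_i(Q)$
\ENDFOR
\STATE remove $v$ from the remaining lists $L_i$ and $R_i$
\FOR{each closed group of level $i$ whose winner has just died and that still has an alive entry}
\STATE find its new winner $P$; {\bf if} $i-1>k$ {\bf then} add $(P,i-1)$ to $Z$
\ENDFOR
\ENDFOR
\end{algorithmic}
\caption{\textsc{lt-cleanup}$(v,k)$}
\label{alg:cleanup}
\end{algorithm}

\subsection{Description of \textsc{lt-fixup}}

The fixup is one Dijkstra-like pass over all pairs. To \emph{offer} a path $P$ from $x$ to $y$ means the following. If no path has been selected for $(x,y)$ in this step, and $\best(x,y)$ is undefined or has a larger key than $P$, then $P$ becomes $\best(x,y)$. This takes one insertion or one decrease-key in $H$. Otherwise nothing happens.

Of the entries admitted in earlier steps, only those in open groups are offered. Every newly admitted entry is offered as well.

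\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\STATE empty $H$ and $\best$; set all distances $D(x,y)$ to $\infty$
\STATE offer every one-vertex path, every edge, and every alive entry in an open group of a level $i>k$ \label{ln:init}
\STATE {\bf for} each $(P,i)\in Z$ {\bf do} \textsc{nominate}$(P,i)$
\WHILE{$H\ne\emptyset$} \label{ln:loop}
\STATE extract from $H$ a path $Q$ of smallest key, say from $x$ to $y$; \emph{select} $Q$; $D(x,y)\leftarrow w(Q)$
\STATE $J\leftarrow\{i\le\lev(Q): S_i(x,y)\text{ is empty}\}$; set $S_i(x,y)\leftarrow Q$ for all $i\in J$ \label{ln:store}
\FOR{each $i\in J$, provided that $|Q|\ge1$}
\IF{the suffix $M$ of $Q$ is a core of level $i$} \label{ln:exts}
\STATE add $x$ to $L_i(M)$; {\bf for} each $y'\in R_i(M)\setminus\{x\}$ {\bf do} \textsc{admit}$(xMy',i)$
\ENDIF
\IF{the prefix $M$ of $Q$ is a core of level $i$}
\STATE add $y$ to $R_i(M)$; {\bf for} each $x'\in L_i(M)\setminus\{y\}$ {\bf do} \textsc{admit}$(x'My,i)$ \label{ln:exte}
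\ENDIF
\IF{$\lev(Q)>i$}
\STATE remove all paths from $W_i(x,y)$, and call \textsc{nominate}$(P,i)$ for each alive one $P$ \label{ln:wake}
\ENDIF
\ENDFOR
\ENDWHILE
\end{algorithmic}
\caption{\textsc{lt-fixup}$(Z,k)$}
\label{alg:fixup}
\end{algorithm}

The key of a path formed in Steps~\ref{ln:exts}--\ref{ln:exte} is obtained in constant time from $Q$, $M$ and the added edge. The two remaining procedures move paths down the levels. The tests in \textsc{nominate} use~(\ref{eq:test}).

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
\STATE append a new entry for $P$ to $T_i(x,y)$; record it in the lists $U_i$ of its prefix and suffix; offer $P$
\IF{this closes a group}
\STATE find the winner $P'$ of the group; {\bf if} $i>0$ {\bf then} \textsc{nominate}$(P',i-1)$
\ENDIF
\end{algorithmic}
\caption{\textsc{admit}$(P=(xa,by),\,i)$}
\end{algorithm}

\begin{algorithm}[H]
\small
\begin{algorithmic}[1]
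\STATE {\bf if} the prefix of $P$ is not in $S_i$ {\bf then} add $P$ to $W_i(x,b)$
\STATE {\bf else if} the suffix of $P$ is not in $S_i$ {\bf then} add $P$ to $W_i(a,y)$
\STATE {\bf else} \textsc{admit}$(P,i)$
\end{algorithmic}
\caption{\textsc{nominate}$(P=(xa,by),\,i)$, where $P$ is an entry of level $i+1$}
\end{algorithm}

\section{New Features in Algorithm \LT}\label{sec:features}

This section gives the intuition for two choices. The proofs do not depend on it.

\paragraph{\bf The readiness test.}
Suppose that every winner were admitted to the next level at once, as in an ordinary tournament. The entries of level $i$ would come from all levels $j\ge i$, and would be locally shortest in different graphs. For a single pair, one deleted vertex could then lie on $r-i+1$ of them, one from each level. Replaying their matches at all levels could take $\Theta(r^2)$ time per pair, which is no better than a heap.

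With the test, Lemma~\ref{lem:disjoint}(c) applies to all entries of a level, wherever they are centered. Holding a nominee back does no harm. If it becomes the shortest path, then its prefix and suffix are selected first, and this releases it in time. The other members of its group cannot be shortest while it is alive.

\paragraph{\bf Groups of four.}
An epoch of level $i$ is half as long as one of level $i+1$, so it can pay for half as many entries. Groups of two would spend this whole allowance on nominees, leaving nothing for the paths centered in level $i$. Groups of four spend half of it, and the total becomes a geometric sum. An open group nominates nobody, since its minimum could change with every admission. Instead we read its at most three entries in each step.

\section{Correctness and Complexity}\label{sec:proof}

We first bound the running time, using $(\ast)$ and the admission rule. Section~\ref{sec:correct} establishes both without using these bounds.

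\subsection{Complexity}

Fewer than $4n^2$ ordered pairs of vertices occur in a phase.

\begin{lemma}\label{lem:death}
The deletion of a vertex $v\notin\{x,y\}$ kills at most one entry of $T_i(x,y)$.
\end{lemma}

\begin{proof}
All alive entries are ready at level $i$. Apply Lemma~\ref{lem:disjoint}(c). \qed
\end{proof}

\begin{lemma}\label{lem:centered}
In one epoch of level $i$, at most $16\cdot2^in^2$ paths centered in level $i$ are admitted to it.
\end{lemma}

\begin{proof}
Fix a pair $(x,y)$, and consider the end of the last step of the epoch in which both $x$ and $y$ are alive. No entry is added to $T_i(x,y)$ later in the epoch. By Lemma~\ref{lem:death}, at most $2^i$ of its entries are dead. The alive ones are internally disjoint.

If $i<r$, each alive entry centered in level $i$ has its own center in its interior, so there are at most $2^i$ of them. The total over all pairs is at most $8\cdot2^in^2$.

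If $i=r$, the alive entries of the pair have distinct first edges. At most $m+2n\cdot2^r\le3m$ edges occur in the phase, and there are fewer than $2n$ choices of $y$. The total is at most $6mn+4\cdot2^rn^2\le16\cdot2^rn^2$. \qed
\end{proof}

\begin{lemma}\label{lem:count}
In one epoch of level $i$, there are at most $40\cdot2^in^2$ admissions to level $i$ and at most $24\cdot2^in^2$ distinct nominees for level $i$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. Level $r$ has no nominees, and Lemma~\ref{lem:centered} bounds its admissions.

Let $i<r$. The epoch lies within one epoch of level $i+1$, in which at most $40\cdot2^{i+1}n^2/4=20\cdot2^in^2$ groups are closed. Each such group supplies at most one first nominee in the epoch of level $i$. It supplies a further one only when its winner dies while both endpoints stay alive. By Lemma~\ref{lem:death} this happens at most once per pair and step, so at most $4\cdot2^in^2$ times in all. Hence there are at most $24\cdot2^in^2$ nominees. Each is admitted at most once, and Lemma~\ref{lem:centered} adds at most $16\cdot2^in^2$ admissions. \qed
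\end{proof}

\noindent{\bf Proof of Theorem~\ref{th:upper}.}
Correctness is Lemma~\ref{lem:correct} below. We split the time into three parts.

\emph{Heap operations.} A step makes at most $n^2$ insertions and extractions in $H$, which take $O(n^2\log n)$ time. Apart from this, an offer takes $O(1)$ amortized time.

\emph{Scans.} A step spends $O(n^2)$ time per level on resetting arrays, finding dead paths in $S_i$, purging the extension lists, reading open groups, and handling selected paths in Steps~\ref{ln:store}--\ref{ln:wake} of Algorithm~\ref{alg:fixup}, not counting list traversals.

\emph{Work on entries and nominees.} In a traversal of an extension list, all elements but at most one yield an admission. An entry is appended once, is visited at most twice through the lists $U_i$, causes at most one replay of its group when it dies, and is discarded once. A nominee waits at most once for its prefix and once for its suffix, so it is passed to \textsc{nominate} at most three times in an epoch. Step~\ref{ln:renom} of Algorithm~\ref{alg:step} reads $O(2^kn^2)$ groups, and we charge this to the new epoch of level $k$. By Lemma~\ref{lem:count}, all of this takes $O(2^in^2)$ time per epoch of level $i$.

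A phase with $s$ steps therefore takes time
\[
O\Bigl(s\,n^2\log n+\sum_{i=0}^{r}\lceil s/2^i\rceil\,2^in^2\Bigr)=O(s\,n^2\log n+2^rn^2).
\]
There are $N+1$ steps in all, and every phase but the last has $s=2^r$. Since $2^rn^2\le mn$, the total is $O(mn+Nn^2\log n)$. Level $i$ occupies $O(2^in^2)$ space, so the space is $O(mn)$.

After a step, $S_0$ holds all current shortest paths, and a path is reported by following suffixes. The weights are used only to compute and compare the keys of paths, so the algorithm is path-comparison-based. \qed

\subsection{Correctness}\label{sec:correct}

\paragraph{\bf Correctness of the tournaments.}

\begin{lemma}\label{lem:inv}
Suppose that $(\ast)$ holds for all selections made so far. Whenever the condition in Step~\ref{ln:loop} of Algorithm~\ref{alg:fixup} is tested, the following hold for each level $i$.
\begin{enumerate}
\item[(a)] $S_i$, $L_i$ and $R_i$ agree with their definitions, and exactly the dead entries are marked.
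\item[(b)] Each nominee that is not ready is in one waiting list, for a prefix or suffix that is missing from $S_i$.
\item[(c)] The alive entries are exactly the ready paths that are centered in level $i$ or are nominees for it. No path has been admitted twice in the epoch.
\end{enumerate}
\end{lemma}

\begin{proof}
We check each event that affects these statements.

\emph{A new epoch.} No path is confirmed or ready at the start of an epoch, and the structures are empty. At a level $i>k$, the sets $V_i$ and $V_{i+1}$ gain no vertex. So whether an alive path is confirmed, centered or a core at that level does not change.

\emph{A deletion.} The cleanup removes exactly the dead paths from $S_i$ and marks exactly the dead entries. If an extension $xM$ or $My$ dies, then either $M$ dies or the added vertex is the deleted one, so the extension lists are correct. A surviving ready path stays ready. A surviving winner stays the winner, because a closed group gains no members. Hence no alive entry has to be withdrawn.

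\emph{A new nominee.} A path must be nominated for level $i$ when its group at level $i+1$ closes, when the previous winner of that group dies, or when level $i$ starts an epoch and level $i+1$ does not. These cases are handled by \textsc{admit}, by the cleanup, and by Step~\ref{ln:renom} of Algorithm~\ref{alg:step}. The set $Z$ is complete before any further group closes, so no nomination is made twice. By~(\ref{eq:test}), \textsc{nominate} admits the path if it is ready and otherwise puts it in a correct waiting list.

\emph{A selection.} Let $Q$ be selected. It is now confirmed at every level $i\le\lev(Q)$. If $S_i(x,y)$ is not empty at such a level, it already equals $Q$ by Lemma~\ref{lem:disjoint}(b). So Step~\ref{ln:store} keeps the tables correct. By $(\ast)$, the prefix and suffix of $Q$ are already stored, and Steps~\ref{ln:exts}--\ref{ln:exte} update their extension lists.

A path $P$ becomes ready at level $i$ when the later of its prefix and suffix is stored in $S_i$. If $P$ is centered in level $i$, its interior is a core, and the earlier of the two is already in an extension list of that core. So $P$ is admitted by Steps~\ref{ln:exts}--\ref{ln:exte} at this selection, and at no other. If $P$ is a waiting nominee, Step~\ref{ln:wake} removes it from its list exactly when the awaited subpath is stored, by~(\ref{eq:test}). It is then admitted, or it moves to the list for its other subpath. \qed
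\end{proof}

\paragraph{\bf Correctness of the selections.}

\begin{lemma}\label{lem:ties}
Suppose that $(\ast)$ holds for all selections made so far, and let $t$ be the current step. Let $P=\pi_t(x,y)$, and let $Q\ne P$ be a path from $x$ to $y$ that is an edge of $G_t$ or an alive entry. Then $\key(P)<\key(Q)$.
\end{lemma}

\begin{proof}
Suppose that $\key(Q)\le\key(P)$. As $P$ is shortest, the two paths have the same weight and the same number of edges. This number is at least $2$, since $P\ne Q$. If $\tp(Q)<\tp(P)$, then $\mathit{code}(Q)<2^{\tp(Q)+1}\le\mathit{code}(P)$, which is impossible. So both paths have the same largest interior vertex $c$.

The prefix of the entry $Q$ was selected at some step $s\le t$. Hence $Q[x,c]=\pi_s(x,c)$ and $s\ge\born(c)$. Also $P[x,c]=\pi_t(x,c)$. The interior vertices of these two subpaths are smaller than $c$, so they were born by step $s$. Lemma~\ref{lem:same} gives $P[x,c]=Q[x,c]$. The same argument with the suffix gives $P[c,y]=Q[c,y]$, a contradiction. \qed
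\end{proof}

\begin{lemma}\label{lem:correct}
Every selection satisfies $(\ast)$, and step $t$ selects a path for every pair $(x,y)$ such that $y$ is reachable from $x$ in $G_t$.
\end{lemma}

\begin{proof}
Consider a test of the loop condition in step $t$, and assume $(\ast)$ for all earlier selections. In this proof, ``selected'' means selected in step $t$.

\emph{Claim.} If $P=\pi_t(x,y)$ is not yet selected but all its proper subpaths are, then $P=\best(x,y)$ and $P$ is in $H$.

No path has been selected for $(x,y)$, by $(\ast)$. By Lemma~\ref{lem:ties} it suffices to show that $P$ has been offered. If $|P|\le1$, this was done in Step~\ref{ln:init} of Algorithm~\ref{alg:fixup}. Otherwise $P$ is ready at every level $i\le\lev(P)$, since its prefix and suffix have been selected. By Lemma~\ref{lem:inv}(c), $P$ is an entry of the level in which it is centered. Let $i$ be the smallest level of which $P$ is an entry.

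If $P$ was admitted to level $i$ in step $t$, it was offered then. Otherwise $i>k\ge0$. If its group was open in Step~\ref{ln:init}, it was offered there. If its group was closed, $P$ is the winner by Lemma~\ref{lem:ties}. Then $P$ is a ready nominee for level $i-1$, and so an entry of level $i-1$ by Lemma~\ref{lem:inv}(c). This contradicts the choice of $i$ and proves the claim.

Now let $(x,y)$ be a reachable pair with no selected path, and let $P=\pi_t(x,y)$. Among the subpaths of $P$ that are not yet selected, let $P'$ have the fewest edges. It is a shortest path by Lemma~\ref{lem:unique}, so the claim puts it in $H$. Thus the loop does not end while such a pair exists.

Suppose that the path $Q$ extracted next runs from $x$ to $y$. If $P'\ne P$, then $P'$ has fewer edges than $P$ and no greater weight. So $\key(P')<\key(P)\le\key(Q)$, contradicting the choice of $Q$. Hence $P'=P$. This means that $Q=\best(x,y)=P$ and that all proper subpaths of $P$ have been selected, which is $(\ast)$. \qed
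\end{proof}

\section{The Lower Bound}\label{sec:lower}

The \emph{union graph} of an update sequence consists of all vertices and edges that ever appear. We let the algorithm know the sequence without its weights and compare any two paths of the union graph at any time. Each comparison returns $<$, $=$ or $>$. The algorithm must identify a shortest path for every reachable pair after every update.

The method is that of Karger, Koller and Phillips~\cite{KKP93} for static APSP. One finds many paths, each of which can be made shortest by a change of weights that affects no comparison between other paths. What is new is an update sequence that overlays their construction at $\log(m/n)$ time scales on the same vertices.

\paragraph{\bf The updates.}
Let $q=\lfloor n/4\rfloor$, and let $\kappa=2^h$ be the largest power of two that is at most $\min(q,m/n)$. Since $160n\le m\le n^2$, we have $q\ge n/5\ge m/(5n)$. So $\kappa>m/(10n)$, which gives $h\ge4$ and $h\ge\frac12\log_2(m/n)$.

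We first insert two sets $X$ and $Y$ of $q$ vertices each. Then we run $\lambda=\lfloor(N-2q)/(4\kappa)\rfloor$ \emph{rounds}, numbered $\rho=0,\dots,\lambda-1$. Each round has its own vertices $u_a,v_a$ for $0\le a<\kappa$, and the following edges:
\begin{itemize}
\item $(x,u_a)$ for all $x\in X$ and all $a$, and $(v_b,y)$ for all $y\in Y$ and all $b$;
\item a \emph{middle edge} $(u_a,v_b)$ whenever $a<b$ and $a,b$ differ in exactly one bit.
\end{itemize}
A round first inserts all $v_b$. Then, for $a=0,\dots,\kappa-1$ in turn, it inserts $u_a$ and deletes $v_a$. Finally it deletes all $u_a$. This takes $4\kappa$ updates. The graph never has more than $2q+2\kappa\le n$ vertices or $2q\kappa+h\kappa/2\le3q\kappa\le m$ edges.

For $1\le z<\kappa$, let $\ell(z)$ be the position of the lowest $1$-bit of $z$. \emph{Bundle} $z$ of a round consists of the edges $(u_a,v_{a+2^{\ell(z)}})$ with $z-2^{\ell(z)}\le a<z$. Each bundle is a matching, and the bundles partition the $h\kappa/2$ middle edges of the round. \emph{Moment} $z$ of a round is the time just after $v_{z-1}$ is deleted.

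\begin{lemma}\label{lem:moment}
At moment $z$, all of bundle $z$ is present. Any other middle edge present belongs to a bundle $z'$ of the same round with $\ell(z')>\ell(z)$.
\end{lemma}

\begin{proof}
The middle edges present are the edges $(u_a,v_b)$ of this round with $a<z\le b$. They include bundle $z$. If such an edge is in bundle $z'\ne z$, then $z'-2^{\ell(z')}\le a<z\le b<z'+2^{\ell(z')}$. So $z$ is not a multiple of $2^{\ell(z')}$. \qed
\end{proof}

\paragraph{\bf The costs.}
We first define auxiliary costs $c$. Let $K=2\kappa^2$, and let $F(\rho,z)=(\rho h+\ell(z))\kappa+z$. The values of $F$ are distinct and less than $\lambda h\kappa$. Within a round, a larger $\ell(z)$ gives a larger $F$. Set
\[
c(x,u_a)=2\kappa a,\qquad c(v_b,y)=\kappa,\qquad c(e)=K\cdot F(\rho,z)\ \text{ for $e$ in bundle $z$ of round $\rho$}.
\]
Call a path $\pi=(x^*,u_{a^*},v_{b^*},y^*)$ \emph{critical} if its middle edge is in a bundle $z$ and $a^*>a_0$, where $a_0=z-2^{\ell(z)}$. For such a path, let $c_\pi$ agree with $c$ except on the following edges of its round:
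\[
c_\pi(x^*,u_a)=2\kappa a_0+(a-a_0)\ \text{ for }a_0\le a\le a^*,\qquad c_\pi(v_{b^*},y^*)=0.
\]
Note that $a^*-a_0<\kappa/2$. Under both $c$ and $c_\pi$, the non-middle edges of a path cost less than $K$ in total. Hence every path has a cost in $[0,B)$, where $B=K\lambda h\kappa$.

\begin{lemma}\label{lem:hide}
Let $\pi$ be critical, with the notation above.
\begin{enumerate}
\item[(a)] At moment $z$ of its round, $\pi$ is the only cheapest path from $x^*$ to $y^*$ under $c_\pi$, and it is not cheapest under $c$.
\item[(b)] Any two paths of the union graph that have the same endpoints and differ from $\pi$ compare in the same way under $c$ and $c_\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:moment}, a cheapest path uses bundle $z$ under either cost function. Under $c$, the path through $u_{a_0}$ is cheaper than $\pi$. Under $c_\pi$, the two outer edges of $\pi$ cost $2\kappa a_0+(a^*-a_0)<2\kappa a_0+\kappa$. Those of any other path through bundle $z$ cost at least $2\kappa a_0+\kappa$.

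(b) Two distinct paths with the same endpoints contain distinct middle edges. If these lie in different bundles or rounds, then $F$ decides the comparison under both cost functions. Otherwise they share no endpoint, so the paths are $P=(x,u_a,v_b,y)$ and $P'=(x,u_{a'},v_{b'},y)$ with, say, $a<a'$. Under $c$, $P$ is strictly cheaper. Under $c_\pi$, the first edge of $P$ is still strictly cheaper than that of $P'$.

Suppose that $c_\pi(P)\ge c_\pi(P')$. Then $P'$ ends with the edge $(v_{b^*},y^*)$, and the costs of the two first edges differ by at most $\kappa$. The modified first edges have costs in $[2\kappa a_0,\,2\kappa a_0+\kappa/2)$. The other edges from $x^*$ in that round have costs that are distinct multiples of $2\kappa$, none equal to $2\kappa a_0$. So both first edges are modified, which gives $x=x^*$ and $a_0\le a'\le a^*$. Then $a'$ and $b^*$ differ in bit $\ell(z)$. Since $(u_{a'},v_{b^*})$ is a middle edge, they differ in no other bit. Thus $a'=a^*$ and $P'=\pi$, a contradiction. \qed
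\end{proof}

\paragraph{\bf The weights.}
It remains to make comparisons between paths with different endpoints useless. Number the vertices of the acyclic union graph $1,\dots,\nu$ in topological order, and let $g(j)=2\nu j^2+j$. For $j<j'$, the difference $g(j')-g(j)$ determines $j$ and $j'$: its residue modulo $2\nu$ is $j'-j$, and the quotient is $j'^2-j^2$. For an edge from $j$ to $j'$, set
\[
w(j,j')=B\cdot(g(j')-g(j))+c(j,j'),
\]
and define $w_\pi$ from $c_\pi$ in the same way. These weights are positive integers bounded by a polynomial in $N$.

A path from $j$ to $j'$ has weight $B(g(j')-g(j))$ plus its cost, which is in $[0,B)$. So paths with the same endpoints compare as their costs do, and the comparison of paths with different endpoints does not depend on the costs. With Lemma~\ref{lem:hide}(b), this shows that \emph{every comparison not involving $\pi$ has the same outcome under $w$ and $w_\pi$}.

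\medskip\noindent{\bf Proof of Theorem~\ref{th:lower}.}
Run the algorithm on the sequence above with weights $w$. Fix a critical path $\pi$, and let $E_\pi$ be the event that some comparison involves $\pi$. Run the algorithm also on $w_\pi$, with the same random bits. If $E_\pi$ does not occur, the two runs are identical, so by Lemma~\ref{lem:hide}(a) at least one of them is wrong. Each is wrong with probability at most $1/3$. Hence $\Pr[E_\pi]\ge1/3$. A comparison involves two paths, so the expected number of comparisons on $w$ is at least one sixth of the number of critical paths.

All middle edges except one per bundle lie on critical paths. A round therefore has $q^2(h\kappa/2-\kappa+1)\ge q^2h\kappa/4$ critical paths, as $h\ge4$. Also $4\kappa\lambda>N-2q-4\kappa\ge N-3n/2\ge N/4$. So there are at least $Nq^2h/64=\Omega(N\,n^2\log(m/n))$ critical paths. \qed

\end{document}
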